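\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{conjx}[thmx]{Conjecture}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\D}{\mathbb D}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\std}{\mathrm{std}}
\newcommand{\orb}{\mathrm{orb}}
\newcommand{\eq}{\mathrm{eq}}
\newcommand{\tD}{\widetilde D}
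\newcommand{\tbD}{\widetilde{\mathbf D}}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Fr}{Fr}

\title[Uniqueness of exact orbifold fillings]{Uniqueness of exact orbifold fillings of links of terminal quotient singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\C^n/G$ be an isolated terminal singularity with $G$ solvable. We prove that every exact orbifold filling of its contact link has a single singular point, modelled on $\C^n/G$, and is diffeomorphic to $\D^{2n}/G$. This extends the Eliashberg--Floer--McDuff theorem and confirms a conjecture of Zhou for every $G$ that does not contain the binary icosahedral group, in particular for all lens spaces and for all odd $n$. The main step holds without solvability: the map from $G$ to the fundamental group of a filling is onto and has perfect kernel. We also determine when there is an exact cobordism between two such links.
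\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A theorem of Eliashberg, Floer and McDuff \cite{McD} says that the ball is, up to diffeomorphism, the only exact filling of the standard contact sphere. The sphere is the link of a smooth point, and the next simplest links are those of isolated quotient singularities. If a finite group $G\subset U(n)$ acts freely on $S^{2n-1}$, then the link $(S^{2n-1}/G,\xi_{\std})$ of $\C^n/G$ bounds the exact symplectic orbifold $\D^{2n}/G$. For $n=2$, deformations of the singularity give other fillings. For $n\ge 3$ the singularity is rigid \cite{Sch}, and Zhou conjectured that in the terminal case this rigidity is a symplectic phenomenon.

\begin{conjx}[{\cite[\S 1.4]{Z}}]\label{conj}
If $\C^n/G$ is an isolated terminal singularity, then all exact orbifold fillings of its link are diffeomorphic as orbifolds.
\end{conjx}

For $G\neq 1$ the conjecture implies that the link has no exact filling by a manifold. This weaker statement includes Eliashberg's conjecture on $\RP^{2n-1}$, and cases of it are the main results of \cite{RP,GN,Z}. Conjecture \ref{conj} itself was proved for the trivial group in \cite[Theorem C]{GZ}, and for $G=\Z/2$ with $n$ odd in \cite[\S 6.3]{Z}. For $G=\Z/2$ and $n\ne 2^k$, Gironella and Zhou \cite[Theorem G]{GZ} showed that a filling has exactly one singular point. We prove the conjecture for all solvable groups.

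\begin{thmx}\label{thm:main}
Let $\C^n/G$ be an isolated terminal singularity with $G\neq 1$ solvable, and let $W$ be an exact orbifold filling of $(S^{2n-1}/G,\xi_{\std})$. Then $W$ has exactly one singular point, whose isotropy group is conjugate to $G$ in $U(n)$, and $W$ is diffeomorphic to $\D^{2n}/G$ as an orbifold.
\end{thmx}

By Zassenhaus's classification \cite[Chapter 6]{Wolf}, $G$ is solvable unless it contains the binary icosahedral group $SL_2(\F_5)$. So Theorem \ref{thm:main} covers all cyclic groups, the binary dihedral, tetrahedral and octahedral groups, and every $G$ when $n$ is odd. We do not settle the conjecture for groups containing $SL_2(\F_5)$.

\subsection{Fundamental groups of fillings}
The difficulty is to extend the covering $S^{2n-1}\to S^{2n-1}/G$ over the filling. Holomorphic curves sweeping out a filling often show that the fundamental group of the boundary surjects, see e.g.\ \cite{BGZ} and \cite[\S 5]{Z}. Injectivity is automatic for Weinstein fillings when $n\ge3$, but for exact fillings it is usually a hypothesis. It was recently derived for $ST^*\RP^n$ in \cite{Z26}. For links of quotient singularities we prove the following.

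\begin{thmx}\label{thm:pi1}
Let $\C^n/G$ be any isolated terminal singularity and let $W$ be an exact orbifold filling of its link. Then $G\to\pi_1^{\orb}(W)$ is surjective and its kernel is perfect. Hence the kernel is trivial or isomorphic to $SL_2(\F_5)$.
\end{thmx}

The conclusion of Theorem \ref{thm:main} holds whenever this kernel is trivial. What remains of Conjecture \ref{conj} is therefore to exclude simply connected fillings for $G\cong SL_2(\F_5)$.

Here is the idea of the proof. A mod $p$ surface in $W$ with boundary on the link is dual to a class $\mu$ of degree $2n-2$. For a Hamiltonian of negative slope at infinity, the Floer differential sends $\mu$ to a class $\Theta\mu$ supported in the cylindrical end. To leading order, the orbits in the end compute
\[
\bigoplus_{(g)}H^{*-1-2\age(g)}(C(g);\F_p),
\]
where $C(g)$ is the centralizer of $g$. By terminality, every component of $\Theta\mu$ has positive degree in group cohomology. When the Sylow $p$-subgroup is cyclic, this makes $\Theta\mu$ a multiple of a periodicity class $v$, and so its equivariant $p$-th power is a multiple of the Steenrod power of $v$. On the other hand, the equivariant $p$-th power of $\mu$ is just $\mu$ times a power of the equivariant parameter. These two facts force $\mu$ to vanish on the link. Quaternion Sylow subgroups need a refinement of this argument. The same identity at a large prime gives $H^2(W;\Q)=0$, which removes the higher order terms.

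We take from \cite{Z} the filtration by rational boundary degree, the surjectivity on fundamental groups, and the plan of concluding on the universal cover. Floer theory on exact orbifolds is from \cite{GZ}. Using index positivity to keep curves away from a filling is a standard idea, see \cite[\S 9.5]{CO}. For the role of ages in Floer theory see \cite{MR}, and for the role of the cohomology of $G$ when the covering does extend see \cite{CKZ}. The equivariant pair-of-pants product is due to Seidel \cite{Sei} and Shelukhin--Zhao \cite{ShZ}. No virtual techniques are needed.

\subsection{Exact cobordisms}
Gironella and Zhou \cite{GZ} found pairs of contact manifolds with no exact cobordism in either direction. Theorem \ref{thm:main} gives infinite families of pairwise incomparable contact manifolds in every dimension $2n-1\ge5$.

\begin{corx}\label{cor:cob}
Let $G$ be as in Theorem \ref{thm:main}, and let $G'\subset U(n)$ be any finite group acting freely on $S^{2n-1}$. If $X$ is an exact cobordism with concave end $(S^{2n-1}/G',\xi_{\std})$ and convex end $(S^{2n-1}/G,\xi_{\std})$, then $G'$ is conjugate to $G$ in $U(n)$ and $X$ is diffeomorphic to $[0,1]\times S^{2n-1}/G$.
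\end{corx}

In dimension four, Chen \cite{Chen} showed that symplectic homology cobordisms between standard lens spaces are smooth products. Corollary \ref{cor:cob} needs no assumption on homology.

\subsection*{Organization of the paper}
In \S\ref{s2} we collect facts about links and group cohomology. We set up the Floer complexes in \S\ref{s3} and study the equivariant product in \S\ref{s4}. Theorem \ref{thm:pi1} is proved in \S\ref{s5}. Theorem \ref{thm:main} and Corollary \ref{cor:cob} are proved in \S\ref{s6}.

\section{Basics of links and their groups}\label{s2}

\subsection{Links and exact orbifold fillings}
Throughout, $G\subset U(n)$ is a non-trivial finite group acting freely on $S^{2n-1}$, and $Y=S^{2n-1}/G$. If $g\in G$ has eigenvalues $e^{2\pi i\alpha_j}$ with $0\le\alpha_j<1$, then $\age(g)=\sum\alpha_j$. The singularity is terminal if and only if $\age(g)>1$ for all $g\ne1$ \cite[\S 4]{Reid}, and we assume this. Since $\age(g)+\age(g^{-1})=n$ for $g\ne 1$, we have $n\ge3$ and
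\begin{equation}\label{eq:age}
\age(g)\le n-1-\frac1{|G|}\qquad\text{for all } g\in G.
\end{equation}

An exact orbifold filling of $Y$ is a compact orbifold $W$ with a Liouville form $\lambda$ and convex boundary $(Y,\xi_{\std})$. Its singular set $Z$ is finite, and each singular point is modelled on an isolated quotient singularity \cite[\S 2]{GZ}. Removing small cones around $Z$ leaves a compact connected manifold $M$ with
\[
\partial M=Y\sqcup\partial_-M,\qquad \pi_1(M)=\pi_1^{\orb}(W).
\]
All components of $\partial M$ are rational homology spheres. We allow $Z=\emptyset$.

\subsection{Group cohomology}
Fix a prime $p$. Coefficients are in $\F_p$ unless stated otherwise. The ring $\Lambda=H^*(\Z/p)$ has one basis element $e_k$ in each degree $k\geq 0$. Its polynomial generator is denoted by $\hbar$, so $\hbar=e_2$ for odd $p$ and $\hbar=e_1$ for $p=2$. For a finite group $P$ and a complex $X$ of $\F_pP$-modules, the $p$-th tensor power defines the Steenrod power
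\[
\St:H^j(P;X)\to H^{pj}(P\times\Z/p;X^{\otimes p}).
\]
It commutes with restriction and satisfies $\St(vx)=\pm\St(v)\St(x)$ for $v\in H^*(P)$.

A non-trivial $p$-subgroup $P\subset G$ is cyclic or generalized quaternion \cite[\S 5.3]{Wolf}. So it embeds in $U(1)$ or in $SU(2)$, and we put $\nu=2$ or $\nu=4$ accordingly. Let $v\in H^\nu(P)$ be the Euler class of this representation.

\begin{lemma}\label{lem:v}
Let $(\St v)$ be the ideal of $H^*(P\times\Z/p)=H^*(P)\otimes\Lambda$ generated by $\St(v)$.
\begin{enumerate}
\item For a subgroup $P'\subset P$ and $m\ge \nu$, every class in $H^m(P')$ is a multiple of $v|_{P'}$.
\item If $\hbar\psi\in(\St v)$, then $\psi\in(\St v)$.
\item If $\phi\in H^*(P)$ and $\phi\otimes1\in(\St v)$, then $\phi=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from the Gysin sequence, since $S^{\nu-1}/P'$ has dimension less than $m$. We have $\St(v)=\pm(v^p-\hbar^jv)$ for some $j>0$. For odd $p$ this is the product $\prod_{i\in\F_p}(v+i\hbar)$. For $p=2$ it holds because the Stiefel--Whitney classes of the representation vanish in degrees $1,\dots,\nu-1$. By periodicity, $v$ is not a zero divisor in $H^*(P)$. So if $\hbar\psi=\St(v)\xi$, then reducing modulo $\hbar$ shows that $\hbar$ divides $\xi$. This gives (2). For (3), a non-zero multiple of $\St(v)$ has degree at least $j$ as a polynomial in $\hbar$.
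\end{proof}

\begin{lemma}\label{lem:Q}
Let $Q$ be a generalized quaternion $2$-group, and let $\Gamma$ be obtained from $Q$ by adjoining a central element $\tau$ with $\tau^2=-1$. If $\psi\in H^2(\Gamma;\F_2)$ vanishes on $\langle h,\tau\rangle$ for every $h\in Q$ of order $4$, then $\psi$ vanishes on $Q$.
\end{lemma}
\begin{proof}
Consider the central extension of $\Gamma$ by $\Z/2$ defined by $\psi$. The two lifts of an element have the same square. If $h\in Q$ has order $4$, then $h^2=\tau^2$ and the extension splits over $\langle h,\tau\rangle$, so $\tilde h^2=\tilde\tau^2$. Write
\[
Q=\langle s,t\mid s^2=t^2=(st^{-1})^m\rangle,\qquad |Q|=4m.
\]
The elements $s$, $t$ and $(st^{-1})^{m/2}$ have order $4$. Hence any lifts of $s$ and $t$ satisfy these relations, and the extension splits over $Q$.
\end{proof}

\section{Floer complexes of exact orbifold fillings}\label{s3}

\subsection{Hamiltonians}\label{ss:ham}
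The Liouville flow identifies the complement of the skeleton in the completion $\widehat W$ with $(\C^n\setminus0)/G$. Collapsing the skeleton gives a continuous map $\varpi:\widehat W\to\C^n/G$. We write $r=\pi|z|^2$ on either space, put $W_\epsilon=\{r\le\epsilon\}$, and assume $W=W_1$. The action of a loop is $\cA(x)=-\int x^*\lambda+\int H\,dt$. Inputs are at $s=+\infty$, differentials increase action, and a critical point of a small Hamiltonian has degree equal to its Morse index.

Fix a Morse function $f\ge0$ on $W$ and a compatible almost complex structure, forming a Morse--Smale pair and equal to $r$ and $i$ near $\partial W$. We ask that $f^{-1}(0)=Z$, and that the other critical values depend only on the index and increase with it. Near a critical point we take the pair to be standard in a Darboux chart, so that its germ at a non-singular critical point depends only on the index.

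Let $\eta>0$ be small and let $a>1$ be irrational. On $\C^n/G$ take a concave function of $r$ which equals $\eta r$ for $r\le1$, equals $\eta(3-r)$ near $r=2$, and has slope $-a$ for $r\ge3$. Perturb it near its maximum by a small Morse function on $Y$. We arrange that the result is $\eta$ times a fixed function on $\{r\le 2\}$. Then add a small time-dependent function supported in $\{2<r<3\}$, so that all orbits of period $1$ and $p$ are non-degenerate.

For $0<\epsilon<1/2$, define $H$ on $\widehat W$ to be this function on $\{r\ge\epsilon\}$ and $\eta\epsilon f$ on $W_\epsilon$, which we identify with $W$ by the Liouville flow. The $1$-periodic orbits of $H$ are of four kinds:
\begin{enumerate}
\item \emph{singular} orbits, the possibly twisted constant loops at $Z$, of action $0$;
\item \emph{inner} orbits, the other critical points of $f$, of action in $(0,\eta\epsilon)$;
\item \emph{boundary} orbits, the critical points in $\{1<r<2\}$, of action in $(\eta,2\eta)$;
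\item \emph{non-constant} orbits in $\{2<r<3\}$, of action greater than $2\eta$.
\end{enumerate}
The same list holds for period $p$, with the bounds multiplied by $p$. Orbits of the last two kinds are called \emph{outer}.

Every orbit has the usual parity. An outer orbit $x$ also has a rational \emph{degree} $|x|$, defined by the trivialization $(dz_1\wedge\dots\wedge dz_n)^{|G|}$ of a power of the canonical bundle. This is the boundary grading of \cite[\S 3.2]{Z}.

\subsection{Moduli spaces}\label{ss:moduli}
We follow \cite{Sei,ShZ}. Let $S^\infty$ be the unit sphere in $\C^\infty$, or in $\R^\infty$ if $p=2$, with its free $\Z/p$-action. Fix an invariant Morse--Smale pair with one orbit of critical points in each index, compatible with the coordinate shift. Its Morse cochain complex $R$ satisfies $R^{\Z/p}=\Lambda$, and the shift acts as $\hbar$. Complexes involving $S^\infty$ are completed $\hbar$-adically.

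Let $\Sigma\to\R\times\R/\Z$ be the cyclic $p$-fold cover branched at one point, with $p$ positive ends and one negative end. A \emph{solution} is a map $u$ to $\widehat W$ satisfying $(du-X_H\otimes dt)^{0,1}=0$ and converging to periodic orbits, in one of three settings:
\begin{itemize}
\item[(F)] the domain is $\R\times\R/\Z$;
\item[(E)] the domain is $\R\times\R/p\Z$, and the data depend on a gradient line $w(s)$ in $S^\infty$;
\item[(P)] the domain is $\Sigma$, and the data depend on such a $w(s)$, except at $s=+\infty$.
\end{itemize}
The data are $\Z/p$-equivariant and shift invariant. We take $J=i$ on $\{\epsilon\le r\le1\}$ and on $\{r\ge3\}$. In (F) and (E), $J$ is independent of the domain and of $w$ on $\{r\le2\}$, and equals $i$ near $r=2$. In (P), $J$ may depend on both in $\{1<r<3\}$ and near the inner orbits, and it converges rapidly at the ends. In (P) we also add a small Hamiltonian term, supported over a compact part of $\Sigma$ and near the non-singular $1$-periodic orbits, to make the solutions of zero energy regular.

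On $W_\epsilon$ all data are rescaled from fixed data on $W$. On $\{r\ge\epsilon\}$ they are restricted from fixed data on $\C^n/G$, which we call the \emph{model}. We choose $\eta$ first. Next we choose the Hamiltonian term, small compared with all gaps between actions. We then make the data generic, for the model and for all $\epsilon$ in a sequence tending to $0$. Finally we take $\epsilon$ small in this sequence.

We only use solutions with non-singular inputs. They have no automorphisms, and exactness excludes bubbling, so transversality, compactness and gluing are as for manifolds \cite[\S\S 2--3]{GZ}. We check after Lemma \ref{lem:barrier} that they do not break at singular orbits.

\subsection{Shrinking the filling}
Where $\epsilon\le r\le 1$, the equation says that $e^{2\pi\eta s}u$ is holomorphic. Hence $\log(r\circ u)$ is subharmonic there. For a regular value $\rho\in[\epsilon,1]$ put
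\[
\Phi(\rho)=\frac1\rho\int_{\partial\{r\circ u\le\rho\}}(u^*\lambda-H\,dt).
\]
This is $1/4\pi$ times the flux of $\log(r\circ u)$, so $\Phi$ is non-negative and non-decreasing. Write the action of the output minus the actions of the inputs as $\cA_{\rm in}+\cA_{\rm out}$, where $\cA_{\rm out}$ collects the outer orbits. By Stokes' theorem, the energies of $u$ on $\{r\circ u\le\rho\}$ and on $\{r\circ u\ge\rho\}$ are
\begin{equation}\label{eq:stokes}
\cA_{\rm in}+\rho\Phi(\rho)\qquad\text{and}\qquad \cA_{\rm out}-\rho\Phi(\rho).
\end{equation}
In (P), each formula has a small error if that part of $u$ meets the support of the Hamiltonian term.

\begin{lemma}\label{lem:limit}
Let $u_k$ be solutions for $\epsilon_k\to0$, or translates of solutions along the cylinder or along an end. A subsequence of $\varpi\circ u_k$ converges locally uniformly to a map $\bar u$ into $\C^n/G$, and smoothly away from $\bar u^{-1}(0)$. Either $\bar u\equiv0$, or the zeros of $\bar u$ are isolated and near each of them $e^{2\pi\eta s}\bar u$ lifts to a holomorphic map from a branched cover to $\C^n$.
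\end{lemma}
\begin{proof}
The $u_k$ have bounded energy and lie in $\{r\le3\}$ by the maximum principle. There $H$, $X_H$ and $\lambda$ are bounded independently of $\epsilon$ in the metric given by $J$. By the Courant--Lebesgue lemma, each point of the domain is the centre of a disc of radius between $\delta$ and $\sqrt\delta$ whose boundary has image of length $O(|\log\delta|^{-1/2})$. By exactness, the graph of $u_k$ over this disc has small area.

The graph is pseudo-holomorphic, and the geometry of $\{r\ge\rho\}$ is fixed once $\epsilon_k<\rho$. So by the monotonicity lemma, $\varpi\circ u_k$ maps each point of the disc close to the boundary loop or close to $0$. As the disc is connected, its image has small diameter. The Arzel\`a--Ascoli argument gives $\bar u$, and elliptic regularity gives smooth convergence away from the zeros.

Let $F$ be a homogeneous $G$-invariant polynomial of degree $m>0$. Near a zero of $\bar u$, the function $e^{2\pi m\eta s}F(\bar u)$ is continuous, and holomorphic wherever it is non-zero. It is therefore holomorphic by Rad\'o's theorem. Hence the set of non-isolated zeros is open and closed. The last claim is the removable singularity theorem.
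\end{proof}

\begin{lemma}\label{lem:barrier}
If the Hamiltonian term and $\epsilon$ are small, then a solution whose output is not outer lies in $W_\epsilon$.
\end{lemma}
\begin{proof}
We have $\cA_{\rm out}\le0$. By \eqref{eq:stokes}, the energy outside $W_\epsilon$ is at most the error term. If $u$ stays in $\{r\le1\}$ there is no error, and the claim follows. Otherwise $u$ meets $\{r=3/4\}$. Suppose this happens for a sequence in which $\epsilon$ and the Hamiltonian term tend to zero. The proof of Lemma \ref{lem:limit} then gives a limit of zero energy through $\{r=3/4\}$. This is impossible, since that level contains no periodic orbit.
\end{proof}

Comparing actions inside $W_\epsilon$, we see that a solution with non-singular inputs has a non-singular output. So singular orbits never occur in a breaking.

\begin{lemma}\label{lem:morse}
If $\eta$ is small, then for every $\epsilon$, the solutions of type {\rm(F)} and {\rm(E)} whose output is an inner or boundary orbit are gradient lines of $H$. They are regular if the Morse--Smale condition holds.
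\end{lemma}
\begin{proof}
This is the argument of \cite{SZ}, and we only need to make it uniform in $\epsilon$. The input is constant by action, so $u$ lies in $\{r\le2\}$ by the integrated maximum principle \cite[Lemma 7.2]{AS}. By \eqref{eq:stokes} we have $\Phi\le\cA_{\rm out}=O(\eta)$, so the energy of $u$ in $\{r\le\rho\}$ is $O(\eta\rho)$.

Divide the metric by a smoothing of $\max(r,\epsilon)$. The new metric, $J$ and $X_H/\eta$ have bounded geometry uniformly in $\epsilon$, and the part of $u$ in any unit ball has energy $O(\eta)$. The usual bubbling argument gives $\sup|du|=o(1)$ as $\eta\to0$.

The loops $u(s,\cdot)$ are thus short. They form a continuous family tending to a non-singular constant, so they lift to closed loops in orbifold charts. Hence $\xi=\partial_tu$ satisfies $\|\xi\|_{L^2}\le C\|\nabla_t\xi\|_{L^2}$ with $C$ uniform. Differentiating the equation gives $|\nabla_s\xi+J\nabla_t\xi|\le o(1)|\xi|$, and integrating by parts gives $\|\nabla_t\xi\|_{L^2}\le o(1)\|\xi\|_{L^2}$. So $\xi=0$. The same estimate shows that the kernel and cokernel of the linearized operator are independent of $t$.
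\end{proof}

Consider a moduli space all of whose asymptotic orbits are outer. Its \emph{formal dimension} is the degree of the output minus the degrees of the inputs, plus the index difference of $w$ in (E) and (P), minus $1$ in (F) and (E). This is the expected dimension for solutions that avoid $W_\epsilon$.

\begin{proposition}\label{prop:confine}
For small $\epsilon$, the moduli spaces of negative formal dimension are empty. Those of formal dimension $0$ consist of solutions avoiding $W_\epsilon$, and they coincide with the moduli spaces of the model in $(\C^n\setminus0)/G$.
\end{proposition}
\begin{proof}
We first consider solutions $\bar u$ of the model with outer asymptotics and finitely many zeros as in Lemma \ref{lem:limit}. Take a coordinate $z$ at a zero and diagonalize the local monodromy. Then
\[
\bar u=e^{-2\pi\eta s}\big(z^{\alpha_1}f_1,\dots,z^{\alpha_n}f_n\big),\qquad 0<\alpha_j\le1,
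\]
with $f_j$ holomorphic. The sum $\alpha=\sum\alpha_j$ is either $n$ or the age of a non-trivial element. So $\alpha>1$.

These solutions are equivariant maps from branched covers of the domain to $\C^n$, with a point constraint at each zero of trivial monodromy, so they form a Fredholm problem. Each zero lowers the relative first Chern number by $\alpha$, and its position adds two parameters. The expected dimension is therefore
\begin{equation}\label{eq:dim}
(\text{formal dimension})-\sum_{\text{zeros}}(2\alpha-2).
\end{equation}
A zero forces $\Phi\ge1/|G|$. By \eqref{eq:stokes} and the smallness of $\eta$, the output is then non-constant, so the solution passes through $\{2<r<3\}$. Hence all these spaces are regular for generic $J$, by the argument of \cite{FHS}.

Now fix a moduli space and let $u_k$ be elements of it for $\epsilon_k\to0$. Each circle on which $s$ is constant lies between an input and the output, so it has action at least $\eta/2$. If some translates of $\varpi\circ u_k$ converged to $0$, the energy bound would give such circles of bounded length in $\{r\le o(1)\}$, and their action would tend to $0$. Thus no limit in Lemma \ref{lem:limit} is identically zero, and no end of a limit tends to $0$.

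The usual breaking argument now shows that a subsequence converges to a broken solution of the model. It is broken only at outer orbits and at critical points in $S^\infty$, and it has finitely many zeros. The formal dimension is the sum of those of the pieces plus the number of breakings. By \eqref{eq:dim} it is non-negative, and it is positive if there is a zero. If every $u_k$ meets $W_{\epsilon_k}$, then there is a zero. The same compactness argument shows that the model has finitely many solutions of formal dimension $0$, so these avoid $\{r\le\epsilon\}$ for small $\epsilon$.

Up to the shift, only finitely many moduli spaces have formal dimension at most $0$. So one $\epsilon$ works for all of them.
\end{proof}

\subsection{The complexes}\label{ss:complex}
Let $C$ be the $\Z/2$-graded Floer complex generated by the non-singular $1$-periodic orbits. It has subcomplexes $N\subset D\subset C$, generated by the non-constant and by the outer orbits. Put $I=C/D$. By Lemma \ref{lem:morse},
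\[
H^*(I)=H^*(M,\partial_-M),\qquad H^*(C/N)=H^*(M,\partial M),\qquad H^*(D/N)=H^{*-1}(Y).
\]
Let $\Theta:H(I)\to H(D)$ be the connecting map. Its composition with $H(D)\to H(D/N)$ is restriction to $Y$.

Solutions of type (E) define a complex of free $\F_p[\Z/p]$-modules, generated by pairs of a critical point in $S^\infty$ and a non-singular $p$-periodic orbit. Let $C_\eq$ be its invariant part, with subcomplexes $N_\eq\subset D_\eq$. By Lemma \ref{lem:morse}, $C_\eq/N_\eq=(C/N)\otimes\Lambda$. We get a connecting map
\[
\Theta_\eq:H(I)\otimes\Lambda\to H(D_\eq),
\]
which commutes with the shift and with cup product by $\Lambda$.

The degree of a generator of $D_\eq$ includes the Morse index in $S^\infty$. By Proposition \ref{prop:confine}, the differentials of $D$ and $D_\eq$ have the form $d=d_0+d'$. Here $d_0$ has degree $1$ and is computed in the model, and $d'$ raises degree by more than $1$. The \emph{level} of a class is the supremum of the $j$ for which it has a representative in degrees $\ge j$. If the level is finite, the $d_0$-cohomology is non-zero in that degree and parity.

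\begin{remark}\label{rmk:graded}
If $H^2(M;\Q)=0$, then a power of our trivialization extends over $W$. All the complexes are then $\Q$-graded, formal dimensions are actual dimensions, and $d=d_0$.
\end{remark}

To compute $d_0$ we lift to $\C^n$. Let $E$ be a principal $G$-bundle over $\R/\Z$. We say it has monodromy $g$ if equivariant maps $E\to\C^n$ correspond to paths with $gx(t+1)=x(t)$. Let $\tD(E)$ be the complex generated by the equivariant maps $E\to\C^n$ that cover outer orbits, with differential counting equivariant solutions of the model.

For a bundle $E$ over $\R/p\Z$, define $\tbD(E)$ in the same way, using critical points in $S^\infty$ and solutions of type (E). Let $\Gamma(E)$ be the group of bundle automorphisms of $E$ that cover rotations by integers. It is an extension of $\Z/p$ by $\Aut(E)\cong C(g)$. These groups act freely on the generators, and rigid solutions avoid the origin by \eqref{eq:dim}. Summing over isomorphism classes, we get
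\begin{equation}\label{eq:sectors}
(D,d_0)=\bigoplus_E\tD(E)^{\Aut(E)},\qquad (D_\eq,d_0)=\bigoplus_E\tbD(E)^{\Gamma(E)}.
\end{equation}

\begin{lemma}\label{lem:model}
Let $E$ have monodromy $g$. The cohomology of $\tD(E)$ has a basis consisting of an odd class of degree $2\age(g)+1$ and an even class of degree greater than $2n$. The same holds for $\tbD(E)$, with $2np$ in place of $2n$.
\end{lemma}
\begin{proof}
Adding the constant orbit $0$ to $\tD(E)$ gives the Floer complex of the model Hamiltonian on $g$-twisted loops in $\C^n$. Its cohomology agrees with that of the Hamiltonian $-ar$, whose only orbit is $0$.

For a non-degenerate Hamiltonian $br$, the orbit $0$ is even and has degree $-2\sum\lambda_j$. Here $\lambda_j$ is the largest number below $b$ such that $e^{-2\pi i\lambda_j}$ is the $j$-th eigenvalue of $g$. This degree is $2\age(g)$ for $b=\eta$, and it exceeds $2na$ for $b=-a$. The long exact sequence gives the first claim.

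Since $S^\infty$ is contractible, projection to the generators over one minimum is a quasi-isomorphism from $\tbD(E)$ to the ordinary complex of period $p$. This gives the second claim.
\end{proof}

We may also use coefficients in a local system $\cL$ of $\F_p$-vector spaces on $M$, by parallel transport along $u(\cdot,0)$. The summands in \eqref{eq:sectors} then become $(\tD(E)\otimes\cL)^{\Aut(E)}$.

\begin{corollary}\label{cor:level}
Suppose that $p\nmid|G|$.
\begin{enumerate}
\item For every $\cL$, the map $H^{\rm even}(D;\cL)\to H(D/N;\cL)$ is zero.
\item A non-zero odd class in $H(D)$ has level at most $2n-1-2/|G|$.
\item Every class in $H(D_\eq)$ has level at least $1$.
\end{enumerate}
\end{corollary}
\begin{proof}
Taking $\Aut(E)$-invariants is exact. By Lemma \ref{lem:model}, an even class has level greater than $2n$, while $D/N$ lies in degrees at most $2n$. This gives (1). Part (2) follows from Lemma \ref{lem:model} and \eqref{eq:age}. For (3), $\tbD(E)^{\Gamma(E)}$ computes $H^*(\Gamma(E);\tbD(E))$, which vanishes in degrees below $1$.
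\end{proof}

The next statement is the orbifold version of a result in \cite[\S 5]{Z}.

\begin{proposition}\label{prop:onto}
The map $G=\pi_1(Y)\to\pi_1(M)$ is surjective. Consequently $H^j(I)=0$ for $j>2n-2$, for every $p$.
\end{proposition}
\begin{proof}
Take $p\nmid|G|$ and $\cL=\F_p[\pi_1(M)]$. The restriction $H^{2n-1}(M,\partial_-M;\cL)\to H^{2n-1}(Y;\cL)$ factors through $H^{\rm even}(D;\cL)$, so it is zero. By duality, $H_0(Y;\cL)\to H_0(M;\cL)$ is injective. This says that the preimage of $Y$ in the universal cover of $M$ is connected. Finally, $H^j(I)=H_{2n-j}(M,Y)$.
\end{proof}

\section{The equivariant pair-of-pants product}\label{s4}

\subsection{The product and the connecting map}
Solutions of type (P) define a shift invariant chain map
\[
\cP:(R\otimes C^{\otimes p})^{\Z/p}\to C_\eq.
\]
By Lemma \ref{lem:barrier}, it sends tensors with at least one factor in $D$ into $D_\eq$. So it induces a map $(R\otimes I^{\otimes p})^{\Z/p}\to I\otimes\Lambda$. By Proposition \ref{prop:confine}, its restriction to $D^{\otimes p}$ does not lower degree, and its degree preserving part $\cP_0$ is computed in the model. For a class $x\in H(D)$ of pure parity, put
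\[
\Fr(x)=[\cP(e_0\otimes x^{\otimes p})]\in H(D_\eq).
\]
We use the following local computation, due to Seidel for $p=2$ and to Shelukhin and Zhao for odd $p$.

\begin{theorem}[{\cite[\S 6]{Sei}, \cite{ShZ}}]\label{thm:local}
Let $x$ be a $1$-periodic orbit in a symplectic manifold, such that $x$ and its iterate $x^p$ are non-degenerate. The local product, which counts solutions near the solution of zero energy, becomes an isomorphism on cohomology after inverting $\hbar$. It sends $e_0\otimes x^{\otimes p}$ to $c\,\hbar^kx^p$, where $k$ is determined by the degrees and $c\in\F_p^\times$ depends only on the germ of $H$ along $x$.
\end{theorem}

\begin{proposition}\label{prop:eigen}
For $\mu\in H^{2n-2}(I)$ we have
\begin{equation}\label{eq:eigen}
\Fr(\Theta\mu)=c\,\Theta_\eq(\mu\otimes\hbar^k),
\end{equation}
where $c\in\F_p^\times$ and $\hbar^k$ has degree $(p-1)(2n-1)$.
\end{proposition}
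\begin{proof}
Represent $\mu$ by a combination $\sum a_qq$ of inner orbits of index $2n-2$, and consider $\cP(e_0\otimes\mu^{\otimes p})$ in $I\otimes\Lambda$. The solutions involved lie in $W_\epsilon$. By action, no output has index less than $2n-2$, and outputs of index $2n-2$ come only from the local products. These have a common coefficient $c'\neq 0$, and $a_q^p=a_q$. The terms of higher index are exact by Proposition \ref{prop:onto}. So in cohomology
\begin{equation}\label{eq:inner}
\cP(e_0\otimes\mu^{\otimes p})=c'\mu\otimes\hbar^{k'},\qquad \deg\hbar^{k'}=(p-1)(2n-2).
\end{equation}

Let $A$ be the complex with generators $\alpha$ and $\beta=d\alpha$, of degrees $0$ and $1$. Map it to $C$ by sending $\alpha$ to $\sum a_qq$. Then $\beta$ goes to a cocycle representing $\Theta\mu$. Let $B\subset A^{\otimes p}$ be spanned by the monomials other than $\alpha^{\otimes p}$. Since $A^{\otimes p}$ is acyclic,
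\[
e_0\otimes\beta^{\otimes p}=d(c''e_{p-1}\otimes\alpha^{\otimes p}+\xi)\qquad\text{for some }\xi\in(R\otimes B)^{\Z/p}.
\]
The quotient $B/\langle\beta^{\otimes p}\rangle$ consists of free modules, so $e_0\otimes\beta^{\otimes p}$ is non-zero in the Tate cohomology of $B$. Hence $c''\ne0$.

Now apply $\cP$. The image of $\xi$ lies in $D_\eq$, and $e_{p-1}$ is a power of $\hbar$. So \eqref{eq:eigen} follows from \eqref{eq:inner} and the definition of $\Theta_\eq$.
\end{proof}

\begin{proposition}\label{prop:level}
If a non-zero class $x\in H(D)$ of pure parity has level $\ell$, then $\Fr(x)$ has level at most $p\ell$.
\end{proposition}
\begin{proof}
Invert $\hbar$, which can only increase levels. Filter the source and target of $\cP_0$ by action. In the associated graded complexes, $\Z/p$ freely permutes the non-diagonal tensors and the $p$-periodic orbits that are not iterates, so these contribute no cohomology. What remains is a sum of local products. By Theorem \ref{thm:local}, $\cP_0$ is a quasi-isomorphism for $d_0$. The filtrations by degree are complete, so $\cP$ induces an isomorphism on cohomology that preserves levels.

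There is a linear functional $\phi$ on $D$, of pure parity, with $\phi(x)=1$, which vanishes on coboundaries and in degrees $>\ell$. Apply $\phi^{\otimes p}$ and take the coefficient of $e_0$. The resulting functional vanishes on coboundaries and in degrees $>p\ell$, and it is non-zero on $e_0\otimes x^{\otimes p}$. So this class has level at most $p\ell$.
\end{proof}

\subsection{Divisibility}
In this subsection we assume $H^2(M;\Q)=0$. By Remark \ref{rmk:graded}, $d=d_0$ and $\cP=\cP_0$ on the outer complexes.

Let $E_0$ be a $G$-bundle over $\R/p\Z$ with monodromy $g$, and let $K\subset\Gamma(E_0)$ be a $p$-subgroup. It acts trivially on the line spanned by the odd class of Lemma \ref{lem:model}. So for $j\le2np$, taking the $E_0$-component in \eqref{eq:sectors} defines a map
\[
H^j(D_\eq)\to H^j(K;\tbD(E_0))\cong H^{j-1-2\age(g)}(K),\qquad y\mapsto y_{E_0,K}.
\]
In this range it is $\Lambda$-linear through the homomorphism $K\to\Z/p$. In the same way, if $E$ is a bundle over $\R/\Z$ with monodromy $h$ and $P\subset\Aut(E)$ is a $p$-subgroup, then $x\in H^{2n-1}(D)$ defines a class
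\begin{equation}\label{eq:component}
x_{E,P}\in H^m(P),\qquad m=2n-2-2\age(h).
\end{equation}
By \eqref{eq:age} we have $m>0$. If $x$ has odd parity, then $x_{E,P}=0$ unless $m$ is an even integer.

\begin{proposition}\label{prop:div}
Let $x\in H^{2n-1}(D)$ have odd parity. Let $K=P\times\langle\kappa\rangle\subset\Gamma(E_0)$, where $P\subset\Aut(E_0)$ is a non-trivial $p$-group, and $\kappa$ has order $p$ and covers the generator of $\Z/p$. Then $\Fr(x)_{E_0,K}\in(\St v)$ in each of the following cases.
\begin{enumerate}
\item $P$ is cyclic.
\item $P$ is generalized quaternion, $E_0=\R/2\Z\times G$, and $\kappa$ acts on the first factor only. If $n=4$, we also assume that $x_{E,Q}=0$ for the bundle $E$ with monodromy $-1$ and every Sylow $2$-subgroup $Q\subset G$.
\end{enumerate}
\end{proposition}
\begin{proof}
Represent $x$ by a cocycle, with components $x(E')\in\tD(E')$. Consider the finite set of isomorphism classes of $G$-bundles $E$ over $\Sigma$ that are identified with $E_0$ over the negative end. Write $E_1,\dots,E_p$ for the restrictions to the positive ends. Counting equivariant solutions $E\to\C^n$ of the model gives a chain map
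\[
\cP_E:R\otimes\tD(E_1)\otimes\dots\otimes\tD(E_p)\to\tbD(E_0).
\]
Rigid solutions avoid the origin. Conversely, a solution in $(\C^n\setminus0)/G$ with a lift of its output determines such an $E$ and an equivariant solution. Hence the $E_0$-component of $\Fr(x)$ is represented by
\[
\sum_E\cP_E\big(e_0\otimes x(E_1)\otimes\dots\otimes x(E_p)\big).
\]

The group $K$ permutes the bundles $E$. The stabilizer $S$ of $E$ acts on $E$, because a bundle isomorphism over $\Sigma$ is determined by its restriction to one end. The map $\cP_E$ is $S$-equivariant. So the term of $E$ defines a class $y_E\in H^*(S)$, and the orbit of $E$ contributes the transfer of $y_E$ to $K$.

If $\kappa\notin S$, this transfer factors through the transfer from $S$ to $S\times\langle\kappa\rangle$. That map is zero, since the index is $p$ and restriction is surjective.

If $\kappa\in S$, then $S=P'\times\langle\kappa\rangle$ with $P'\subset P$, and $\kappa$ identifies the bundles $E_i$ equivariantly for $P'$. Under this identification the input of $\cP_E$ is the Steenrod power of the class of $x(E_1)$ in $H^*(P';\tD(E_1))$. Suppose that $x_{E_1,P'}$ is a multiple of $v$. Since $\cP_E$ is $H^*(S)$-linear, $y_E$ is then a multiple of $\St(v)$, and so is its transfer by the projection formula.

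It remains to show that $x_{E_1,P'}$ is a multiple of $v$. In case (1) it is zero or has degree $m\ge2$, so Lemma \ref{lem:v}(1) applies.

In case (2), $E/\kappa$ is a $G$-bundle over the cylinder with the branch value removed. Its monodromy is trivial at the negative end and has square $1$ at the branch value. So the monodromy $h$ of $E_1$ satisfies $h^2=1$, which means $h=\pm1$. By \eqref{eq:component}, $m=2n-2$ if $h=1$, and $m=n-2$ if $h=-1$. Since a quaternion group acts freely on $S^{2n-1}$, $n$ is even. Thus $m\ge4$ and Lemma \ref{lem:v}(1) applies, unless $n=4$ and $h=-1$. In that case the class is zero by assumption.
\end{proof}

\section{Fundamental groups}\label{s5}

We first apply \eqref{eq:eigen} at a large prime.

\begin{proposition}\label{prop:b2}
We have $H^2(M;\Q)=0$.
\end{proposition}
\begin{proof}
Suppose not. Since $\partial M$ consists of rational homology spheres, there are classes $\bar\mu\in H^{2n-2}(M,\partial M;\Z)$ and $\beta\in H^2(M,\partial M;\Z)$ whose product is a non-zero integer. Choose a prime $p>(n-1)|G|$ not dividing this integer. Let $\mu$ be the image of $\bar\mu$ in $H^{2n-2}(I)$.

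We claim that $\Theta\mu\ne0$. This is dual to the vanishing of symplectic cohomology in \cite[\S 3.2]{Z}. If $\Theta\mu=0$, then $\mu$ lifts to an even class in $H(C)$. Its image in $H^*(M,\partial M)$ is $\bar\mu$ plus a multiple of the top class. Let $V$ be a generic closed submanifold of the interior of $M$ dual to $\beta$. Counting solutions of type (F) with $u(0,0)\in V$ gives a chain map of $C$. It preserves $N$, and by Lemma \ref{lem:morse} it induces multiplication by $\beta$ on $H(C/N)$. Hence the top class of $H^*(M,\partial M)$ lifts to $H(C)$.

The top class is represented by a boundary orbit $y$ of index $2n$. So there is an even cocycle $y+\xi$ with $\xi\in N$. It lies in $D$ and is non-zero in $H(D/N)$. This contradicts Corollary \ref{cor:level}(1) and proves the claim.

Now compare levels in \eqref{eq:eigen}. By Corollary \ref{cor:level}(2) and Proposition \ref{prop:level}, the left side has level at most $p(2n-1-2/|G|)$. By Corollary \ref{cor:level}(3), the right side has level at least $(p-1)(2n-1)+1$. This gives $p\le(n-1)|G|$, a contradiction.
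\end{proof}

We can now use Proposition \ref{prop:div} at the primes dividing $|G|$.

\begin{proposition}\label{prop:H1}
For every prime $p$, the map $H_1(Y;\F_p)\to H_1(M;\F_p)$ is injective.
\end{proposition}
\begin{proof}
We may assume that $p$ divides $|G|$. By duality, we must show that every $\mu\in H^{2n-2}(M,\partial_-M)$ restricts to zero on $Y$. Let $P$ be a Sylow $p$-subgroup of $G$. By transfer, it suffices to show that the pullback $\phi\in H^{2n-2}(S^{2n-1}/P)=H^{2n-2}(P)$ of $\mu$ is zero.

\textbf{Case 1:} $P$ is cyclic or $n\ne4$. Let $E_0$ be the trivial bundle and let $K=P\times\Z/p$. Put
\[
\psi=\Theta_\eq(\mu\otimes1)_{E_0,K}\in H^{2n-2}(K).
\]
By \eqref{eq:eigen} and Proposition \ref{prop:div}, $\hbar^k\psi\in(\St v)$. So $\psi\in(\St v)$ by Lemma \ref{lem:v}(2).

By Lemma \ref{lem:morse}, the quotient of $\tbD(E_0)$ by the non-constant orbits is the tensor product of $R$ with a shifted Morse complex of $S^{2n-1}$. Projection to this quotient induces an $H^*(K)$-linear map to $H^*(S^{2n-1}/P)\otimes\Lambda$, which sends $\psi$ to $\pm\phi\otimes1$. The target agrees with $H^*(K)$ in degrees at most $2n-2$. Hence $\phi\otimes1\in(\St v)$, and $\phi=0$ by Lemma \ref{lem:v}(3).

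\textbf{Case 2:} $P$ is generalized quaternion and $n=4$. We carry out the constructions twice, for the periods $(1,2)$ and $(2,4)$. The Hamiltonian $2H_{2t}$ is again of the form in \S\ref{ss:ham}, and for it we use the data of type (E) over one minimum in $S^\infty$. The smallness and genericity conditions can be met for both constructions at once. Let $\Theta'$ be the connecting map of $2H_{2t}$.

In the first construction, let $E_0$ be the bundle over $\R/2\Z$ with monodromy $-1$. Translation by $1$ is a central element $\tau\in\Gamma(E_0)$ with $\tau^2=-1$. For a Sylow $2$-subgroup $Q\subset G$ put
\[
\psi=\Theta_\eq(\mu\otimes1)_{E_0,\langle Q,\tau\rangle}\in H^2(\langle Q,\tau\rangle).
\]
If $h\in Q$ has order $4$, then $\kappa=h\tau$ has order $2$ and $\langle h,\tau\rangle=\langle h\rangle\times\langle\kappa\rangle$. By \eqref{eq:eigen}, Proposition \ref{prop:div}(1) and Lemma \ref{lem:v}(2), the restriction of $\psi$ to this subgroup is a multiple of $\St(v)$. As $\St(v)$ has degree $4$, the restriction is zero. By Lemma \ref{lem:Q}, $\psi$ vanishes on $Q$.

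Projecting to the generators over the chosen minimum shows that $(\Theta'\mu)_{E_0,Q}=0$. This is the extra hypothesis of Proposition \ref{prop:div}(2) for the second construction. The argument of Case 1 now applies to that construction and gives $\phi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pi1}]
Surjectivity is Proposition \ref{prop:onto}. Let $G_0$ be the kernel and suppose $G_0\ne1$. The universal cover of $W$ is a finite cover, and it is an exact orbifold filling of $S^{2n-1}/G_0$. The singularity $\C^n/G_0$ is terminal by the age criterion. Applying Proposition \ref{prop:H1} to this cover gives $H_1(G_0;\F_p)=0$ for all $p$. So $G_0$ is perfect. The only non-trivial perfect group with a free linear action on a sphere is $SL_2(\F_5)$ \cite[\S 6.2]{Wolf}.
\end{proof}

\section{Uniqueness of exact orbifold fillings}\label{s6}

We use three classical results.
\begin{itemize}
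\item[(a)] If a finite group acts smoothly on a homology sphere with two fixed points and freely elsewhere, then the two tangent representations are isomorphic over $\R$. This is due to Atiyah--Bott and Milnor \cite[\S 7]{AB}, \cite[\S 12]{Mil}.
\item[(b)] Let $V$ and $V'$ be unitary representations of a finite cyclic group, of the same dimension and free on the unit spheres. If every element has the same age in $V$ and in $V'$, then the character of $V\oplus\overline{V'}$ is real. This is the terminal lemma \cite[Theorem 5.4]{Reid}.
\item[(c)] A smooth $h$-cobordism whose two ends are diffeomorphic to the same spherical space form of dimension at least $5$ is diffeomorphic to a product. This is due to Kwasik and Schultz \cite{KS}. For lens spaces see \cite[Corollary 12.13]{Mil}.
\end{itemize}

\begin{proposition}\label{prop:standard}
If $G\to\pi_1^{\orb}(W)$ is an isomorphism, then $W$ has exactly one singular point, its isotropy group is conjugate to $G$ in $U(n)$, and $M$ is diffeomorphic to $[0,1]\times Y$.
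\end{proposition}
\begin{proof}
The universal cover $\widetilde W$ is an exact orbifold filling of $(S^{2n-1},\xi_{\std})$. It is a manifold by \cite[Theorem C]{GZ}, and hence a ball by \cite{McD}.

Each $g\ne1$ has finitely many fixed points on $\widetilde W$. It has at least one by Brouwer's theorem. It has at most one by Smith theory, applied to a power of $g$ of prime order. Counting pairs of a non-trivial element and its fixed point gives
\[
|G|-1=\sum_{z\in Z}|G|\Big(1-\frac1{|G_z|}\Big),
\]
where $G_z$ is the isotropy group. Each summand is at least $|G|/2$. So $Z$ is a single point and $G_z=G$. Let $o\in\widetilde W$ be the fixed point, let $V'=T_o\widetilde W$, and let $V=\C^n$ be the given representation.

By (a) applied to $\widetilde W\cup\D^{2n}$, the characters of $V$ and $V'$ have the same real part. To compare the imaginary parts, it suffices by (b) to show that each $g\ne1$ has the same age in $V$ and in $V'$.

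Lift $H$ to the completion of $\widetilde W$, and consider its Floer complex on $g$-twisted loops. By Remark \ref{rmk:graded} and Proposition \ref{prop:confine}, this complex is graded, and it consists of the subcomplex $\tD(E)$, where $E$ has monodromy $g$, together with the orbit $o$. That orbit is even, of degree $2\age_{V'}(g)$. Projection to $o$ induces the continuation map from slope $-a$ to slope $\eta$.

We have $SH^*(\widetilde W)=0$ \cite[Corollary 6.5]{biased}. The twisted symplectic cohomology groups are unital modules over this ring, so they vanish too. By duality, the continuation map above is zero when $a$ is large. Hence $do$ is a non-zero odd class in the cohomology of $\tD(E)$. Lemma \ref{lem:model} now gives $\age_{V'}(g)=\age_V(g)$. Therefore $V'\cong V$ as unitary representations.

The universal cover of $M$ is a ball with a smaller open ball removed, and both boundary components of $M$ carry its fundamental group. So $M$ is an $h$-cobordism with both ends diffeomorphic to $Y$. It is a product by (c).
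\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A solvable group has no non-trivial perfect subgroup. So $G\to\pi_1^{\orb}(W)$ is an isomorphism by Theorem \ref{thm:pi1}. By Proposition \ref{prop:standard}, $W$ is obtained from $\D^{2n}/G$ by attaching a collar.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cob}]
Fill the concave end of $X$ by the quotient of a $G'$-invariant star-shaped domain in $\C^n$. The result is an exact orbifold filling of $Y$. By Theorem \ref{thm:main} it has a singular point, which must be the origin, so $G'$ is conjugate to $G$. Then $X$ is diffeomorphic to $M$, which is a product by Proposition \ref{prop:standard}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} M. Abouzaid and P. Seidel, \emph{An open string analogue of Viterbo functoriality}, Geom. Topol. 14 (2010).

\bibitem{AB} M. F. Atiyah and R. Bott, \emph{A Lefschetz fixed point formula for elliptic complexes. II. Applications}, Ann. of Math. 88 (1968).

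\bibitem{BGZ} K. Barth, H. Geiges and K. Zehmisch, \emph{The diffeomorphism type of symplectic fillings}, J. Symplectic Geom. 17 (2019).

\bibitem{CKZ} D. Cant, E. Kilgore and J. Zhang, \emph{Equivariant Floer cohomology for contactomorphisms of quotient spaces}, arXiv:2602.21152.

\bibitem{Chen} W. Chen, \emph{Orbifold adjunction formula and symplectic cobordisms between lens spaces}, Geom. Topol. 8 (2004).

\bibitem{CO} K. Cieliebak and A. Oancea, \emph{Symplectic homology and the Eilenberg--Steenrod axioms}, Algebr. Geom. Topol. 18 (2018).

\bibitem{FHS} A. Floer, H. Hofer and D. Salamon, \emph{Transversality in elliptic Morse theory for the symplectic action}, Duke Math. J. 80 (1995).

\bibitem{GN} P. Ghiggini and K. Niederkr\"uger-Eid, \emph{On the symplectic fillings of standard real projective spaces}, J. Fixed Point Theory Appl. 24 (2022).

\bibitem{GZ} F. Gironella and Z. Zhou, \emph{Exact orbifold fillings of contact manifolds}, arXiv:2108.12247.

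\bibitem{KS} S. Kwasik and R. Schultz, \emph{On $h$-cobordisms of spherical space forms}, Proc. Amer. Math. Soc. 127 (1999).

\bibitem{McD} D. McDuff, \emph{Symplectic manifolds with contact type boundaries}, Invent. Math. 103 (1991).

\bibitem{MR} M. McLean and A. F. Ritter, \emph{The McKay correspondence for isolated singularities via Floer theory}, J. Differential Geom. 124 (2023).

\bibitem{Mil} J. Milnor, \emph{Whitehead torsion}, Bull. Amer. Math. Soc. 72 (1966).

\bibitem{Reid} M. Reid, \emph{Young person's guide to canonical singularities}, in Algebraic Geometry, Bowdoin 1985, Proc. Sympos. Pure Math. 46, Amer. Math. Soc., 1987.

\bibitem{SZ} D. Salamon and E. Zehnder, \emph{Morse theory for periodic solutions of Hamiltonian systems and the Maslov index}, Comm. Pure Appl. Math. 45 (1992).

\bibitem{Sch} M. Schlessinger, \emph{Rigidity of quotient singularities}, Invent. Math. 14 (1971).

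\bibitem{biased} P. Seidel, \emph{A biased view of symplectic cohomology}, in Current Developments in Mathematics 2006, Int. Press, 2008.

\bibitem{Sei} P. Seidel, \emph{The equivariant pair-of-pants product in fixed point Floer cohomology}, Geom. Funct. Anal. 25 (2015).

\bibitem{ShZ} E. Shelukhin and J. Zhao, \emph{The $\Z/(p)$-equivariant product-isomorphism in fixed point Floer cohomology}, J. Symplectic Geom. 19 (2021), arXiv:1905.03666.

\bibitem{Wolf} J. A. Wolf, \emph{Spaces of Constant Curvature}, 6th ed., AMS Chelsea, 2011.

\bibitem{RP} Z. Zhou, \emph{$(\RP^{2n-1},\xi_{\std})$ is not exactly fillable for $n\ne2^k$}, Geom. Topol. 25 (2021).

\bibitem{Z} Z. Zhou, \emph{On fillings of contact links of quotient singularities}, arXiv:2208.06086.

\bibitem{Z26} Z. Zhou, \emph{Symplectic $\mathbb{CP}^n$ recognition and filling rigidity via Rabinowitz Floer homology}, arXiv:2611.23833.

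\end{thebibliography}

\end{document}
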